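# Every odd-dimensional sphere has a symplectic foliation of codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct on $S^{2n+1}$ a smooth codimension-one foliation with dense leaves, together with an exact 2-form that is symplectic on every leaf. Hence every odd-dimensional sphere carries a regular Poisson structure of corank one. This was previously known only up to dimension five.

## 1. Introduction

Lanius [La] looked for Poisson structures on spheres that are as simple as possible, and found on each $S^{2n}$ one that is symplectic off the equator. For $n\ge2$ some degeneration is unavoidable. On $S^{2n+1}$ one can hope for none: a Poisson structure of constant rank $2n$, that is, a codimension-one foliation with a leafwise symplectic form. The best previous results are as follows.

- The Reeb foliation gives such a structure on $S^3$.
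- Mitsumatsu [Mi] constructed one on $S^5$, and recorded the higher spheres as an open problem [Mi, §7.2]. Gironella, Niederkrüger and Toussaint [GNT] modified his example to have no closed leaves. None of these examples is *strong*, meaning that the leafwise form extends to a closed 2-form.
- In higher dimensions, general existence theorems are known for the weaker notion of a leafwise *conformal* symplectic structure [BM, GT].

**Theorem.** *Let $n\ge2$, and let $\Sigma$ be $S^{2n+1}$ or any homotopy $(2n+1)$-sphere bounding a parallelizable manifold. Then $\Sigma$ carries a $C^\infty$ codimension-one foliation with all leaves dense, and a 1-form $\lambda$ such that $d\lambda$ is symplectic on every leaf.*

These foliations are strong, so the theorem is new even for $S^5$. Strong symplectic foliations have been proposed as the higher-dimensional analogue of taut foliations [MT, GNT]. By Novikov's theorem $S^3$ has no taut foliation; the analogous statement thus fails in every higher odd dimension.

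**Corollary.** *A sphere $S^m$, $m\ge2$, has a nonzero Poisson structure of constant rank if and only if $m=2$ or $m$ is odd.*

For even $m$ the tangent bundle has no proper nonzero subbundle, so such a structure would be symplectic.

The proof has three parts.

1. We construct Donaldson hypersurfaces that avoid a concave contact boundary and still satisfy the Lefschetz theorem (§4).
2. Overtwisted concave boundaries can therefore be used as a temporary source of flexibility. This yields closed, highly connected examples (§5).
3. Dehn twists in the leaves kill the remaining homology and correct the smooth structure (§§6–7). The necessary Lagrangian spheres come from zero sets of entire functions (§3).

## 2. Conventions and quoted results

Foliations are smooth and cooriented. An *exact foliation* is a compact connected manifold $X^{2N+1}$ with a codimension-one foliation $\mathcal F$ and a 1-form $\lambda$ such that $d\lambda$ is leafwise symplectic. The boundary, if nonempty, is required to be *conical*. This means that it has a collar $S^1_t\times Y\times[1,3]_\rho$ with $\partial X=\{\rho=1\}$, with leaves $\{t=\text{const}\}$, and with $\lambda=\rho\alpha_0$ for a contact form $\alpha_0$ on the closed manifold $Y$.

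An exact foliation is *admissible* if:

- it is minimal, that is, all leaves are dense;
- its Haefliger structure is null-homotopic;
- $X$ is given a stable framing that induces the stable complex structure of $(T\mathcal F,d\lambda)$.

Besides Kervaire–Milnor surgery [KM] and a lattice theorem stated in §3, we use three h-principles.

**(M)** *Meigniez [Me, Theorem A′].* On a compact connected manifold of dimension at least 4, take a cooriented Haefliger structure of codimension one and a cooriented hyperplane field. Suppose that near the boundary both come from one foliation transverse to the boundary. Then they are homotopic, relative to the boundary, to those of a minimal foliation.

**(BEM)** *Borman–Eliashberg–Murphy [BEM, Theorems 1.6 and 1.2].* Let a leafwise almost contact structure on a foliation $\mathcal H$ be contact near a closed set $A$. Suppose it contains finitely many disjoint compact transverse families of overtwisted balls outside $A$, and that these meet every leaf of the restriction of $\mathcal H$ to the complement of $A$. Then it is homotopic, relative to $A$ and the balls, to a leafwise contact structure. On a single manifold with a fixed overtwisted ball, the same holds parametrically and relative to a subcomplex of parameters.

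**(EM)** *Eliashberg–Murphy [EM, Theorem 1.1, in its sutured form].* Consider a connected almost symplectic sutured cobordism of dimension at least 6 between nonempty contact manifolds, with overtwisted negative end. It has a Liouville cobordism structure in the given relative homotopy class.

We use (EM) as in [BM, §3], on the following *blocks* $\mathsf B$:

- a *saddle block* $\{|Q|\le\epsilon,\ |x_-||x_+|\le\epsilon\}\subset\mathbb R^{2N}$, where $Q=-|x_-|^2+|x_+|^2$ is indefinite;
- the *product block* $\mathbb D^{2N-1}\times[-\epsilon,\epsilon]$, where $Q$ is the last coordinate.

Choose contact structures on the faces $Q=\pm\epsilon$ by (BEM). Then (EM) gives a Liouville form $\lambda_{\mathsf B}$ whose Liouville field is a positive multiple of $-\nabla Q$ near $\partial\mathsf B$. On the product block we take the standard contact structure at $Q=-\epsilon$, an overtwisted one at $Q=\epsilon$, and the homotopy class of the trivial cobordism.

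**Lemma 2.1.** *Closed admissible exact foliations exist in every dimension $2N+1\ge3$.*

*Proof.* We use the solvmanifolds of [MNW]. Take a totally real number field of degree $N+1$. Its integers form a lattice in $\mathbb R^{N+1}$ and act by translations on the first factor of
$$\mathbb R^{N+1}_x\times\{y\in\mathbb R^{N+1}:y_0+\dots+y_N=0\}.$$
Its totally positive units act by $(x_i,y_i)\mapsto(u_ix_i,\,y_i+\log u_i)$. By Dirichlet's unit theorem the quotient is a closed manifold. Put
$$T\mathcal F=\ker dx_0,\qquad \lambda=\sum_{i=1}^Ne^{-y_i}dx_i .$$
The forms $e^{-y_i}dx_i,\ dy_i$, for $i\ge1$, are a leafwise symplectic coframe. The leaves are dense because the lattice projects densely to the $x_0$-axis.

The Haefliger structure is induced by the section $x_0$ of a flat $\mathbb R$-bundle with affine holonomy. Following Muller and Tsuboi, identify $\mathbb R$ with $(0,1)$ so that $|x_0|=\exp\exp(1/v)$ at small distance $v$ from an endpoint. Affine maps become infinitely tangent to the identity at both endpoints, so they extend by the identity to $\mathbb R$. In the enlarged flat bundle our section is homotopic to the constant section $2$, which induces the trivial Haefliger structure. ∎

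## 3. Lagrangian spheres and entire hypersurfaces

Let $E$ be a stably framed symplectic $2n$-manifold, $n\ge2$. A neighbourhood of a parametrized embedded Lagrangian sphere is identified with part of the quadric $\sum z_j^2=1$ in $\mathbb C^{n+1}$. Call the sphere *framed* if the framing of $E$ is homotopic there to the one the quadric inherits from $\mathbb C^{n+1}$.

The Dehn twist along such a sphere is the monodromy of the family $\sum z_j^2=e^{i\theta}$. It therefore preserves the framing of $E$ up to homotopy, and takes framed spheres to framed spheres.

Let $\mathcal G(E)$ be the graph whose vertices are the oriented framed spheres, two being joined when their intersection number is $\pm1$. A *complete system* is a finite connected set $\mathcal L$ of vertices, twelve of which have the intersection matrix of the standard distinguished basis of the singularity
$$U_{12}:\quad z_1^3+z_2^3+z_3^4+z_4^2+\dots+z_{n+1}^2.$$

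Give the free abelian group $\mathbb Z^{\mathcal L}$ the intersection form. For odd $n$, let $q$ be its mod 2 quadratic refinement equal to $1$ on the basis. Call $v\in\mathbb Z^{\mathcal L}$ a *root* if $v\cdot w=1$ for some $w$, and

- for even $n$, $v\cdot v$ equals the self-intersection number of a Lagrangian sphere;
- for odd $n$, $q(v)=1$.

**(EJ)** *Ebeling [Eb, §5.3] and Janssen [Ja]; see [Be] for this use of $U_{12}$.* The roots form one orbit of the group generated by the Picard–Lefschetz transformations of the basis.

To see that their theorems apply, note that adjacent basis vectors lie in one orbit. For even $n$ the $U_{12}$ lattice is complete in Ebeling's sense, and in particular contains two orthogonal hyperbolic planes. For odd $n$ it contains the unimodular skew-symmetric vanishing lattice $E_6$.

**Lemma 3.1.** *Let $\mathcal L$ be a complete system.*

1. *The class of every root is represented by a sphere in the component of $\mathcal L$ in $\mathcal G(E)$.*
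2. *Every homomorphism $\mathbb Z^{\mathcal L}\to\mathbb Z$ vanishes on some root.*
3. *Any complete system whose span in $H_n(E)$ is contained in the span of $\mathcal L$ lies in the component of $\mathcal L$.*

*Proof.* (1) A Dehn twist fixes its own sphere up to orientation, so it preserves that sphere's component. Now apply (EJ).

(2) For even $n$, identify two hyperbolic planes with the integer $2\times2$ matrices, with quadratic form $\det$. Smith normal form shows that the kernel of any functional contains a hyperbolic plane. For odd $n$, the kernel of a functional on $E_6$ contains a unimodular plane. In both cases this plane contains a root.

(3) Lift the class of a member of the other system to $v\in\mathbb Z^{\mathcal L}$. Lifting a neighbour gives $w$ with $v\cdot w=1$. If $v$ is a root, (EJ) lets us choose $w$ to be a root. Otherwise $n$ is odd and $q(v)=0$, and then one of $w$, $w+v$ is a root. Now apply (1). ∎

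**Lemma 3.2.** *Let $F$ be an entire function on $\mathbb C^{n+1}$, $n\ge2$, such that for some $\eta>0$*
$$|F|+\Bigl|dF-\tfrac12F\sum\bar z_j\,dz_j\Bigr|\ge\eta\, e^{|z|^2/4}.\tag{1}$$
*Then $Z=F^{-1}(0)$ is nonempty and $(n-1)$-connected. Every finite subset of $H_n(Z)$ lies in the span of a complete system.*

*Proof.* Let $\mathcal P$ be the space of polynomials of degree at most $13$, and put $Z_p=\{F=p\}$. For $p$ in a compact set, (1) gives
$$|d(F-p)|\ge\tfrac\eta2e^{|z|^2/4}$$
on $Z_p$ outside a fixed ball. So singular points cannot escape to infinity, and symplectic parallel transport between smooth members of the family is complete.

The set $\{(z,p):z\in\operatorname{Sing}Z_p\}$ is an affine bundle over $\mathbb C^{n+1}$. It projects properly to $\mathcal P$, hence with finite fibres, and its image $\mathcal D$ is an irreducible analytic hypersurface. The polynomials giving a degenerate singular point, or two singular points, have codimension at least two.

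For generic $p$, therefore, $F-p:\mathbb C^{n+1}\to\mathbb C$ is a Lefschetz fibration with finitely many critical points over each compact set. Its regular fibre is symplectomorphic to $Z$. Thus a contractible space is obtained from $Z$ by attaching $(n+1)$-cells along vanishing cycles. It follows that $Z$ is nonempty and $(n-1)$-connected, and that vanishing cycles generate $H_n(Z)$. They are framed Lagrangian spheres.

Let $\Delta$ be the set of classes of all oriented vanishing cycles of the family over $\mathcal P$. The group $\pi_1(\mathcal P\setminus\mathcal D)$ is generated by meridians, and these are conjugate because $\mathcal D$ is irreducible. Hence the Picard–Lefschetz transformations $T_\delta$, $\delta\in\Delta$, generate a group that is transitive on $\Delta$ up to sign.

By prescribing the 13-jet of $F-p$ at the origin we can produce a $U_{12}$ singularity. So $\Delta$ contains a distinguished basis of $U_{12}$. Let $\Delta_0$ be its component in $\Delta$, with edges as in $\mathcal G(Z)$. By Lemma 3.1(2), each $\delta\in\Delta$ is orthogonal to a root of this basis, and that root lies in $\Delta_0$. Thus every $T_\delta$ preserves $\Delta_0$, and $\Delta=\Delta_0$. Any finite set of vanishing cycles therefore extends to a complete system. ∎

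## 4. Hypersurfaces that avoid a conical boundary

Let $X^{2N+1}$ be an admissible exact foliation, with $N\ge3$. Extend the collar to $\rho>0$. Choose a leafwise compatible almost complex structure $J$. On the collar we require that $J$ is independent of $t$, preserves $\xi=\ker\alpha_0$, and sends $\rho\partial_\rho$ to the Reeb field.

Extend the leafwise metric so that $\ker d\lambda$ is orthogonal to the leaves, and multiply it by a large number $k$. All norms and distances refer to this scaled metric.

**Proposition 4.1.** *For large $k$ there is a closed codimension-two submanifold $M_k\subset\operatorname{int}X$, transverse to $\mathcal F$, with the following properties.*

**(a)** *With the induced structures, $M_k$ is an admissible exact foliation and a framed boundary. It meets each leaf of $X$ in a single leaf.*

**(b)** *Up to homotopy, $X$ is obtained from $M_k$ by attaching cells of dimension at least $N$.*

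**(c)** *Let $B(x,R)$ and $P(x,R)$ be the intersections of $M_k$ with the open $R$-balls about $x$ in $X$ and in the leaf of $x$, respectively. For each $R$ there is $R'$ such that, for all large $k$ and all $x$ outside $\{\rho<2\}$:*

1. *$P(x,R')$ is nonempty, and $P(x,R)$ lies in one of its components;*
2. *the map $\tilde H_i(B(x,R))\to\tilde H_i(B(x,R'))$ is zero for $i<N-1$, and for $i=N-1$ its image lies in the image of $H_{N-1}(P(x,R'))$;*
3. *$P(x,R')$ contains a complete system whose span contains the image of $H_{N-1}(P(x,R))$.*

For closed $X$, such hypersurfaces were constructed by Ibort and Martínez Torres [IM], following Donaldson [Do]. The new points are the boundary and part (c). We use Auroux's simplification [Au] and Mohsen's limit sections [Mo]. Near the boundary our hypersurface is modelled on the page of a Giroux–Mohsen open book [Gi].

**Lemma 4.2.** *Let $h:[-2,2]^m\to\mathbb R^{m+1}$ extend holomorphically to the polydisc of radius $10$, with $|h|\le C$. There are $p,\delta_0>0$, depending only on $m$ and $C$, such that for each $\delta<\delta_0$ some $w\in[-\delta,\delta]^{m+1}$ satisfies $|h-w|\ge\delta|\log\delta|^{-p}$ on $[-2,2]^m$.*

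*Proof.* A Taylor polynomial $T$ of degree $d=O(|\log\delta|)$ approximates $h$ within $\delta^2$. Put $e=((m+1)d)^m$. Since $(e+1)^{m+1}>((m+1)ed+1)^m$, there is a nonzero polynomial $G$, of degree at most $e$ in each variable, with $G\circ T=0$.

On $[-\delta,\delta]^{m+1}$, Markov's inequality gives $|\partial_iG|\le e^2\max|G|/\delta$. So $G$ has no zero on a subcube of side $\delta/(2(m+1)e^2)$ containing a maximum point of $|G|$. Take $w$ to be its centre. ∎

*Proof of Proposition 4.1.*

**Step 1: peak sections.** Give the trivial line bundle the connection $\nabla=d-ik\lambda$, and write $\partial+\bar\partial$ for its leafwise part.

At each $x$ choose a foliated chart $(z,t)\in\mathbb C^N\times\mathbb R$, from a precompact family, that is isometric and leafwise complex linear at $x$. Rescale it by $\sqrt k$ and use the radial gauge. As $k\to\infty$, the metric, $J$ and $\nabla$ converge in $C^\infty_{\rm loc}$, uniformly in $x$, to the flat model with connection
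$$d+\tfrac14\sum(z_j\,d\bar z_j-\bar z_j\,dz_j).$$
Its leafwise holomorphic sections are $Fe^{-|z|^2/4}$ with $F$ holomorphic in $z$.

Put $z_0=1$, and define
$$\sigma_{x,j}=z_je^{-(|z|^2+t^2)/4},\qquad 0\le j\le N,$$
cut off at the edge of the chart. For $y\in Y\times\{1\}$, choose a leaf chart with $\xi_y=\{z_N=0\}$. Define similarly the $t$-independent sections $\sigma'_{y,j}=z_je^{-|z|^2/4}$ on the collar, for $0\le j<N$.

Let $s$ be any linear combination of these sections with bounded coefficients, the centres ranging over 1-separated subsets of $X$ and $Y$. Gaussian tails are summable, so all covariant derivatives of $s$ are uniformly bounded.

In the charts at any sequence of points, with $k\to\infty$, a subsequence converges in $C^\infty_{\rm loc}$ to a sum of translates of the model sections. This limit is $F(z,t)e^{-|z|^2/4}$, where $F$ is entire in $(z,t)$ with uniform bounds on compact sets. In particular,
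$$\|\bar\partial s\|_{C^1}\to0.\tag{2}$$

**Step 2: transversality.** We choose the coefficients so that, for some $\eta>0$ independent of $k$,
$$|s|+\bigl|\partial s|_\xi\bigr|\ge\eta\ \text{ on }\partial X,\qquad |s|+|\partial s|\ge\eta\ \text{ on }X.\tag{3}$$

First use the $\sigma'_{y,j}$ to treat the jet $\mathcal Js=(s,\partial s|_\xi)$ on $Y$. Then use the $\sigma_{x,j}$ to treat $\mathcal Js=(s,\partial s)$ on $X$, with coefficients small enough to preserve the first bound.

In both cases the domain has some dimension $m$ and the jet has $m+1$ real components. On a unit ball, the jets of the peak sections at its centre form a uniform frame. The coordinates of $\mathcal Js$ in that frame are, by Step 1, within $o(1)$ of a map as in Lemma 4.2. Adding these peak sections to $s$ changes those coordinates by constants.

Choose a maximal 1-separated set in the domain. Colour it with $O(S^m)$ colours so that points of equal colour are at least $S$ apart. Start with a small $\eta_0$, and suppose $|\mathcal Js|\ge\eta_{i-1}$ on the unit balls of the first $i-1$ colours. For a small fixed $c$, put
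$$\delta_i=c\,\eta_{i-1},\qquad\eta_i=c\,\delta_i|\log\delta_i|^{-p}.$$
Apply Lemma 4.2 with $\delta=\delta_i$ at all points of colour $i$ simultaneously.

The previous bound is at most halved. On a ball of colour $i$, its own correction gives $|\mathcal Js|\ge2\eta_i$ for large $k$. The other corrections contribute $O(\delta_ie^{-S^2/10})$. The recursion gives $|\log\delta_i|=O(i^2)=O(S^{2m})$, so this contribution is less than $\eta_i$ if $S$ is large. This proves (3).

**Step 3: the boundary.** Fix $A>\sup|s|+1$, and put $u=Ae^{-k(\rho-1)}$, cut off near $\rho=3$. Away from the cutoff,
$$\nabla u=-k(d\rho+i\rho\alpha_0)u .$$
This form is complex linear and vanishes on $\xi$. Its norm is at least $c\sqrt k\,u$.

Put $\tilde s=s+u$. It still satisfies (2), and we claim that
$$|\tilde s|+|\partial\tilde s|\ge\eta/4\quad\text{on }X.\tag{4}$$
Outside the layer $\rho-1\le k^{-3/4}$, both $u$ and $\nabla u$ tend to zero, so (3) suffices. The layer has thickness $O(k^{-1/4})$, so on it $|s|+\bigl|\partial s|_\xi\bigr|\ge\eta/2$. Where $u\le\eta/4$ this gives (4), since $\partial\tilde s|_\xi=\partial s|_\xi$. Where $u\ge\eta/4$ we have $|\partial\tilde s|\ge c\sqrt k\,\eta/4-O(1)$. This proves (4).

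On $\partial X$ we have $\operatorname{Re}\tilde s>1$. Moreover $|\tilde s|$ strictly increases outward there, since the normal derivative of $u$ dominates that of $s$.

Let $M_k=\tilde s^{-1}(0)$. By (2) and (4), it is cut out transversely in every leaf, and is symplectic there. The derivative of $\tilde s$ frames its normal bundle, compatibly with the stable complex structures. The preimage of a generic ray from $0$ in the left half-plane is a framed null-cobordism of $M_k$.

**Step 4: proof of (b).** Put $\phi=\log|\tilde s|^2$, and split the leafwise form $\theta=\nabla\tilde s/\tilde s$ into types as $\theta'+\theta''$.

At a critical point of $\phi$ we have $\operatorname{Re}\theta=0$, so $|\partial\tilde s|=|\bar\partial\tilde s|=o(1)$. By (4), $|\tilde s|$ is bounded below there. By (2), $\theta''$ and its first leafwise derivatives are then $o(1)$ at that point. Since $\partial\phi=\theta-\theta''+\overline{\theta''}$, we get
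$$d\partial\phi=-ik\,d\lambda+o(1)$$
on the leaf. Consequently, for leafwise vectors $v$,
$$\operatorname{Hess}\phi(v,v)+\operatorname{Hess}\phi(Jv,Jv)=(-2+o(1))|v|^2 .$$

A real subspace of $\mathbb C^N$ of dimension greater than $N$ contains a complex line. So the Hessian has at least $N$ negative directions. This persists under a small Morse perturbation of $\phi$. Since $\phi$ increases outward at $\partial X$, Morse theory gives (b).

**Step 5: proof of (c).** Suppose (c) fails for some $R$. Take counterexamples with $R',k\to\infty$, and pass to a limit $\sigma=F(z,t)e^{-|z|^2/4}$.

By (4), $F(\cdot,0)$ satisfies (1), so Lemma 3.2 applies to $Z=\{F(\cdot,0)=0\}$. On $\sigma^{-1}(0)$, the derivative $\nabla_t\sigma$ is bounded and $|\partial\sigma|$ is bounded below. So $\partial_t$ lifts to a bounded vector field tangent to $\sigma^{-1}(0)$, and $\sigma^{-1}(0)\cong Z\times\mathbb R$.

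The homology of a bounded part of either manifold has finitely generated image in the whole. Hence all three assertions hold in the limit, with $R+1$ in place of $R$ and some finite $R'$.

The zero sets converge smoothly on compact sets. Lagrangian spheres persist by Moser's argument, since the forms are exact. Their framings and intersection numbers also persist. So the assertions hold for large $k$, a contradiction.

**Step 6: the leaves.** Let $L$ be a leaf of $X$, and put $L'=L\setminus\{\rho<2\}$, which is connected. Apply (c)(1) along paths in $L'$. It shows that $M_k\cap L'$ lies in one component of $M_k\cap L$.

Any other component would be a closed exact symplectic submanifold of some $\{t\}\times Y\times[1,2]$, contradicting Stokes' theorem. So $M_k\cap L$ is a single leaf. It is dense in $M_k$ because $L$ is dense and $M_k$ is transverse to $\mathcal F$. Finally, the restriction of a null-homotopic Haefliger structure is null-homotopic. This proves (a). ∎

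## 5. Raising the connectivity

**Proposition 5.1.** *Let $D^{2N-1}$, $N\ge3$, be a closed admissible exact foliation that is $c$-connected and a framed boundary. Then there is a $\min(c+2,N-1)$-connected admissible exact foliation of dimension $2N+1$ with conical boundary.*

Steps 2 and 3 below follow the method of Bertelson and Meigniez [BM]. We give the argument because we need to prescribe the boundary data. The elimination of cusps goes back to Levine and to Ferry–Wasserman [FW].

*Proof.*

**Step 1: the foliated manifold.** Write $D=\partial V$ with $V$ framed. By framed surgery, make $V$ $(N-1)$-connected. Put
$$X=\partial(V\times\mathbb D^2)=C\cup W,\qquad C=D\times\mathbb D^2,\qquad W=V\times S^1 .$$
The framing of $D$ extends to $X$. By van Kampen's theorem $X$ is simply connected. For $i\le N-1$, the group $\tilde H_i(X)$ is a quotient of
$$H_{i+1}(V\times\mathbb D^2,X)\cong H_{i-1}(V,D)\cong\tilde H_{i-2}(D).$$
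So $X$ is $\min(c+2,N-1)$-connected.

Take $\mathbb D^2$ of radius $1/2$, with polar coordinates $(r,\theta)$. Foliate $C$ by $\mathcal F_D\times\mathbb D^2$, and put
$$\alpha_C=(1-r^2)(\lambda_D-d\theta).$$
For $r>0$ this is part of the symplectization of the leafwise contact form $\lambda_D-d\theta$, and its Liouville field points into $C$. The form $\alpha_C+d\theta$ is smooth across $r=0$, and its differential is leafwise symplectic there too.

The map $SO(2N+1)/U(N)\to SO/U$ is $(2N+1)$-connected. So the framing of $X$ gives an almost contact structure, which we may take to agree with $(T\mathcal F,d\alpha_C)$ on $C$.

Extend the Haefliger structure of $D$ over $V$ by a null-homotopy in a collar, and pull it back to $X$. It is null-homotopic, since it factors through the cone on $D$.

Apply (M) to $W$. We obtain a minimal foliation $\mathcal F$ of $X$, extending that of $C$, with null-homotopic Haefliger structure. It carries a leafwise nondegenerate 2-form $\Omega$ that extends $d\alpha_C$ and is compatible with the framing.

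**Step 2: a leafwise Morse function.** We construct $g:W\to\mathbb R$ with two properties:

- near $\partial W$, it is an inward collar coordinate;
- its leafwise critical set is a finite union of circles, each with a foliated neighbourhood $S^1_t\times\mathbb D^{2N}_x$ on which $g=c(t)+Q(x)$, where $Q$ is a nondegenerate quadratic form of index at least one.

Fix a metric, and let $\triangle$ be the leafwise Laplacian. Every point of $W$ is interior to an embedded leafwise disc $\{|y|\le1\}$ centred in $\operatorname{int}C$. On a thin product neighbourhood of that disc consider
$$-\chi(t)\exp\bigl(-a/(1-|y|^2)\bigr),$$
where $\chi\ge0$ is a bump function. For large $a$, its Laplacian is nonpositive on $W$ and negative at the given point. A finite sum of such functions gives $g_0$ with $\triangle g_0<0$ on $W$.

On a foliated collar of $\partial W$ with coordinate $v\in[0,1]$, cut off $g_0$ within $\{v<1/2\}$ and add a large multiple of $-\exp(-a/(1-v))$. The resulting function $g$ increases with $v$ for $v\le1/2$, and satisfies $\triangle g<0$ elsewhere. So it has no leafwise local minimum.

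After a small generic perturbation, its leafwise critical points are nondegenerate, except for finitely many births and deaths of the form $c(t)+u^3\mp tu+Q(v)$. Let $b_j$ and $d_j$ count the births and deaths involving indices $j$ and $j+1$. Counting the initial and final ends of the critical arcs of index $j$ gives $b_j+b_{j-1}=d_j+d_{j-1}$. Hence $b_j=d_j$.

Pair each death with a birth of the same type. By minimality, join the death to the birth by a positively transverse arc. We take these arcs disjoint, and otherwise disjoint from the critical set. We now continue the dying pair of critical points along the arc.

Near the death, replace $tu$ by $(t-\tau(t)\chi(u,v))u$ for $|t|\le t_0$. Here $\chi$ is a cutoff equal to $1$ near the origin. The function $0\le\tau\le2t_0$ vanishes near $-t_0$ and satisfies $\tau(t)>t$. For small $t_0$, each of these plaques has exactly two critical points, both nondegenerate.

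At $t=t_0$ use the coordinates $y=(u^3+t_0u+Q(v),v)$. In them the old function is $c+y_1$ and the new one is $c+y_1+h(y)$, with $h$ supported in a small ball. The same construction at the birth, with $t$ reversed, gives the same $h$.

Extend these coordinates, chosen with matching orientations, along the arc so that $g=c(t)+y_1$. Replace $g$ there by $g+\mu(t)h(y/\mu(t))$, where $\mu>0$ equals $1$ at the ends and is small in between. After smoothing in $t$, all leafwise critical points are nondegenerate, of index at least one.

It remains to treat a critical circle whose negative eigenbundle is nonorientable. Its neighbourhood is the mapping torus of a map reversing one negative coordinate $x_1$ and one positive coordinate $x_2$. Scale the coordinates so that $Q$ has coefficient $1$ on $x_2^2$, and $-1$ or $3$ on the other squares.

Add $\varphi(|x|^2)$, where $\varphi$ has small support and $\varphi'$ increases from $-2$ to $0$, crossing $-1$ transversely. The critical points are now the origin, whose negative space contains both $x_1$ and $x_2$, and two points interchanged by the monodromy. Both resulting circles have orientable eigenbundles. The parametric Morse lemma gives the required neighbourhoods.

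**Step 3: contact structures on the levels.** Let $\mathcal H$ be the foliation by the level sets of $g$ in the leaves, defined away from the critical circles. The form $\Omega$ induces an almost contact structure on $\mathcal H$. We prescribe contact data in three places.

- Around each saddle circle, put $\lambda_{\mathsf B}$ on $S^1\times\mathsf B$, where $\mathsf B$ is a saddle block. Since $SO(2N)/U(N)$ is simply connected, we can homotope $\Omega$ to equal $d\lambda_{\mathsf B}$ there.
- Around each circle of maxima, homotope $\Omega$ to be constant. On the small level spheres, prescribe a $t$-independent overtwisted contact form $\alpha_0$ in the induced homotopy class.
- In a collar of $\partial W$, use $\lambda_D-d\theta$, modified as follows. Choose a closed transversal in $\partial W$ and a circle of Darboux balls along it, and insert the product block over each ball. At the inner end of the collar the contact structure is then overtwisted on every leaf, by minimality.

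Let $W'$ be $W$ with this collar and small tubes around the maxima removed. The foliation $\mathcal H$ is tangent to $\partial W'$. Each component of $\partial W'$ contains a tube $S^1\times B'$ that meets all its leaves, where $B'$ is a fixed ball with an overtwisted ball in its interior.

Apply (BEM) to the double of $W'$, with slightly smaller saddle blocks deleted. Take for $A$ the remaining parts of the blocks, together with $\partial W'$ minus the open tubes $S^1\times\operatorname{int}B'$.

The hypothesis on overtwisted balls can be met. Near $\partial W'$ the balls already present suffice. A level set near a saddle block can be followed away from that block. So the remaining leaves all meet a compact set disjoint from $A$, and finitely many families of overtwisted balls, inserted by a homotopy, meet them all.

The resulting contact structure can differ from the prescribed one on $\partial W'$ only inside the tubes $S^1\times B'$. The parametric part of (BEM) corrects this in a collar, without changing the homotopy class.

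We have obtained a leafwise 1-form $\alpha$, defined off $D\times\{0\}$ and the circles of maxima. It equals $\alpha_C$ on $C$, equals $\lambda_{\mathsf B}$ on the blocks, and equals $\alpha_0$ near the maxima. Outside the interiors of $C$ and the blocks it satisfies
$$-dg\wedge\alpha\wedge(d\alpha)^{N-1}>0 .$$

**Step 4: the symplectic form.** Extend $g$ over $C$ as a nondecreasing function of $r$, constant near $r=0$. Subtract this constant.

On each block, replace $Q$ in the formula for $g$ by $(1-\chi)Q+\chi\psi(Q)$. Here $\psi$ is nondecreasing, equals the identity near $\pm\epsilon$, and vanishes outside small neighbourhoods of $\pm\epsilon$. The cutoff $\chi$ is constant along the gradient lines of $Q$, vanishes near the side of the block, and equals $1$ outside a small neighbourhood of that side.

Now $g$ is nonincreasing along the Liouville fields on $C$ and on the blocks. Thus $-dg\wedge\alpha\wedge(d\alpha)^{N-1}\ge0$ everywhere, and $(d\alpha)^N>0$ wherever equality holds. By compactness, for large $K$,
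$$\bigl(d(e^{-Kg}\alpha)\bigr)^N=e^{-NKg}\Bigl((d\alpha)^N-NK\,dg\wedge\alpha\wedge(d\alpha)^{N-1}\Bigr)>0$$
on the leaves. This leafwise symplectic form induces our contact structures on the levels, so it is homotopic to $\Omega$.

The form $d\theta$ extends over $W=V\times S^1$ as a closed form $\vartheta$. We can choose $\vartheta$ to be a multiple of $dt$ near each circle of maxima. Then $\lambda=e^{-Kg}\alpha+\vartheta$ is smooth across $D\times\{0\}$. Near the maxima it equals $\rho\alpha_0$ on the leaves, with $\rho=e^{-Kg}$.

Remove small tubes around the maxima, continue the symplectization down to a constant value of $\rho$, and rescale $\lambda$. Extend $\lambda$ from the leaves to a 1-form equal to $\rho\alpha_0$ on the collar. The boundary is now conical. Removing the tubes affects neither minimality nor the stated connectivity. ∎

**Corollary 5.2.** *For every $n\ge2$ there is a closed $n$-connected admissible exact foliation of dimension $2n+3$.*

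*Proof.* Put $N=n+2$. Lemma 2.1 and Proposition 4.1 give a closed connected admissible $D^{2N-1}$ that is a framed boundary.

If $D$ is $c$-connected, apply Proposition 5.1 and then Proposition 4.1. This gives another such manifold of the same dimension, which is $\min(c+2,N-2)$-connected by Proposition 4.1(b). Iterate. ∎

## 6. Killing the middle homology

Let $D^{2n+3}$ be given by Corollary 5.2. Let $M=M_k\subset D$ be given by Proposition 4.1, with $N=n+1$ and $k$ large. Then $M^{2n+1}$ is $(n-1)$-connected and a framed boundary. Fix a leaf $\hat E$ of $D$, and let $E=\hat E\cap M$, a dense leaf of $M$.

**Lemma 6.1.** *There is a component $\mathcal C$ of $\mathcal G(E)$ with the following properties.*

**(P1)** *The spheres in $\mathcal C$ generate $H_n(M)$.*

**(P2)** *There is an embedded product $U\times I\subset M$, with $U$ compact and $I$ an interval, whose slices are symplectic copies of $U$ lying in leaves. The domain $U$ contains a complete system $\mathcal L$. For a dense set of $t\in I$, the slice $U\times\{t\}$ lies in $E$ and $\mathcal L\times\{t\}$ lies in $\mathcal C$.*

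*Proof.* Triangulate $D$ with simplices of diameter at most $1$ and with $M$ as a subcomplex. By Proposition 4.1(c)(1,2), induction on dimension gives an augmentation-preserving chain map
$$r:C_i(D)\to C_i(M),\qquad i\le n.$$
It is the identity on $M$, and it moves supports a distance bounded independently of $k$.

Every $n$-cycle $z$ in $M$ bounds a chain $\sum c_\sigma\sigma$ in $D$. Hence $z=\sum c_\sigma\,r(\partial\sigma)$. So $H_n(M)$ is generated by cycles in the sets $B(x,R_1)$, with $R_1$ independent of $k$. By density we may take $x\in\hat E$.

By (c)(2,3), these classes are spanned by complete systems $\mathcal L_x\subset P(x,R_2)$, with $R_2$ independent of $k$. Apply (c)(3) once more, with $R=R_2+1$, and use Lemma 3.1(3). It follows that all complete systems in $P(x,R_2+1)$ lie in one component of $\mathcal G(E)$. This component is locally constant in $x\in\hat E$, hence constant. Call it $\mathcal C$. This proves (P1).

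For (P2), let $U$ be a compact connected neighbourhood of one system $\mathcal L_x$ in its leaf. It lies in a foliated chart of $D$, so it has trivial holonomy. Transport it to nearby leaves along $\ker(d\lambda|_M)$. The slices lie in $E$ for a dense set of parameters. Each such slice lies in some $P(x',R_2+1)$ with $x'\in\hat E$. ∎

From now on we retain only the foliation, the closed 2-form, the framing, and properties (P1) and (P2).

We may shrink $I$ so that $U\times I$ avoids any given finite union of compact subsets of leaves, since such a set meets only finitely many slices. For a cycle $a$ in $U$, write $a_i=a\times\{t_i\}$, where $t_1<t_2<\cdots$ belong to the dense set in (P2). Each difference $a_i-a_j$ bounds a cylinder in $M$.

For a cycle $L$ in $E$, write $L^+$ for its small positive transverse push-off.

**Lemma 6.2.** *Every class in $H_n(M)$ is represented by a sphere $L\in\mathcal C$. If $n$ is odd and $H_n(M)$ is finite, the rational linking number $\operatorname{lk}(L,L^+)$ can be changed by any even integer without changing the class.*

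*Proof.* By (P1), write the class as a combination $v$ of spheres in $\mathcal C$. Let $U\times I$ avoid these spheres. Any finite subset of $\mathcal C$ extends to a complete system. By Lemma 3.1(1), it is therefore enough to find a root $v+w$ with $w$ null-homologous in $M$.

For even $n$, choose a hyperbolic pair $e,f\in\mathbb Z^{\mathcal L}$ and put
$$w=m(e_1-e_2)+(f_1-f_3).$$
Then $(v+w)^2=v^2+2m$ and $(v+w)\cdot e_3=-1$. A suitable $m$ gives a root.

For odd $n$, choose spheres $a,b\in\mathcal L$ with $a\cdot b=\pm1$. The vectors
$$b_1-b_3\qquad\text{and}\qquad(a_1-a_2)+(b_1-b_3)$$
have $q=0$ and $q=1$ respectively. Both are orthogonal to $v$ and pair to $\pm1$ with $a_3$. One of them gives a root.

For the last assertion, note that $\operatorname{lk}(L,L^+)$ depends only on the class of $L$ in $H_n(E)$. Let $U\times I$ avoid $L$, and add to $L$ the vector
$$w=m(a_3-a_1)+(b_4-b_2).$$
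The sum is again a root. The cylinders bounding $w$ miss $L$, and the interleaved cycles $a_3-a_1$ and $b_4-b_2$ link once. Since $a\cdot a=b\cdot b=0$, the self-linking changes by $\pm2m$. ∎

**Surgery by a Dehn twist.** The following operation is due to Martínez Torres [MT]. A sphere $L\in\mathcal C$ is simply connected, so it has a product neighbourhood $D^*L\times(-1,1)$ on which the 2-form is pulled back from $D^*L$. Choose a slice just below $L$ that does not lie in $E$. Cut along it and reglue by the Dehn twist.

The new manifold $M'$ has a smooth foliation and a closed, leafwise symplectic 2-form. It agrees with $M$ outside a compact subset of one leaf. So the foliation is still minimal, and $E$ is still a leaf.

Topologically, $M'$ is obtained by surgery on $L$, and the trace is the handle of a Lefschetz critical point. Since $L$ is framed, the framing extends over this handle. Hence $M'$ is an $(n-1)$-connected framed boundary, and the framing of $E$ is unchanged up to homotopy.

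Let $H_0$ be the $n$-th homology group of the complement of the surgery sphere, and let $\mu\in H_0$ be its meridian. The Dehn twist changes a cotangent fibre by $\pm L$. So the surgery kills the class $\ell=L^+\pm\mu$, and
$$H:=H_n(M)=H_0/\langle\mu\rangle,\qquad H':=H_n(M')=H_0/\langle\ell\rangle .$$
The group $H_0$ is generated by $\mu$ and the spheres of $\mathcal C$. In $H'$ we have $\mu=\mp L^+$, which is represented by the original sphere in $E$. So (P1) persists. Property (P2) persists after shrinking $I$.

**Proposition 6.3.** *Finitely many such surgeries turn $M$ into a homotopy sphere.*

*Proof.* We follow [KM, §§5–6], choosing the spheres by Lemma 6.2.

If $[L]$ generates an infinite cyclic summand of $H$, then $\mu=0$ by Poincaré duality, and $H'=H/\langle[L]\rangle$. So we can remove the free part of $H$ without changing its torsion.

Suppose now that $H$ is finite and $[L]\ne0$. Then $H_0\otimes\mathbb Q=\mathbb Q\mu\ne0$. Write $\ell=\beta\mu$ rationally.

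- If $\beta\ne0$, then $|H'|=|\beta|\,|H|$.
- If $\beta=0$, then $\mu$ has infinite order in $H'$. So the torsion of $H'$ injects into $H'/\langle\mu\rangle=H/\langle[L]\rangle$.

Thus the torsion strictly decreases whenever $|\beta|<1$.

For even $n$, the rational class $\ell-\beta\mu$ on the boundary $S^n\times S^n$ of the complement bounds in that complement. Its square $\mp2\beta$ therefore vanishes, and $\beta=0$.

For odd $n$, we have $\beta=\operatorname{lk}(L,L^+)\pm1$. Lemma 6.2 lets us arrange $|\beta|<1$ unless $\beta$ is an odd integer. Suppose this exception occurs for every nonzero class. Then the linking form $b$ satisfies $b(x,x)=0$ for all $x$, and so $2b=0$.

By nondegeneracy, choose $y$ with $b([L],y)=1/2$. Perform the surgery with $\beta=1$. The order of the group is unchanged, and the self-linking of $y$ changes by
$$\pm\operatorname{lk}(L,y)^2\equiv\pm\tfrac14\pmod{\mathbb Z}.$$
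So the exception does not occur at the next step.

By induction we reach $H_n=0$. Poincaré duality and simple connectivity finish the proof. ∎

## 7. The smooth structure

We have obtained a homotopy sphere in the group $bP_{2n+2}$ of those bounding parallelizable manifolds. By [KM] this group is finite cyclic. When it is nonzero, it is generated by the boundary of a framed manifold of signature $8$ if $n$ is odd, and of Kervaire invariant one if $n$ is even. We show how to add a generator.

Choose $a,b\in\mathcal L$ with $a\cdot b=\pm1$. Perform surgeries in successive slices of $U\times I$, with total monodromy
$$(\tau_a\tau_b)^6\quad(n\text{ odd}),\qquad\tau_a^4\quad(n\text{ even}).$$

In both cases the variation map $H_n(U,\partial U)\to H_n(U)$ is zero. For odd $n$, this holds because $a,b$ span a unimodular plane on which $\tau_a\tau_b$ has order six. For even $n$, it holds because $\tau_a(a)=-a$. By Mayer–Vietoris, the result is again a homotopy sphere.

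The trace is thus a framed cobordism with a unimodular intersection form, of rank $12$ or $4$. Let $\Lambda$ be the sublattice of combinations of handles whose attaching classes cancel in $\mathbb Za\oplus\mathbb Zb$. By the Picard–Lefschetz formulas, $\Lambda$ is the Milnor lattice of
$$z_1^3+z_2^6+\sum_{j\ge3}z_j^2\quad(n\text{ odd}),\qquad z_1^4+\sum_{j\ge2}z_j^2\quad(n\text{ even}),$$
in $n+2$ variables. Indeed, projecting the Milnor fibre to $z_2$, respectively $z_1$, gives a Lefschetz fibration with this same sequence of twists.

Let $R$ be the radical of $\Lambda$.

- For odd $n$, $\Lambda$ has corank two, $R$ has rank two, and $\Lambda/R=\pm E_8$.
- For even $n$, $\Lambda$ has corank one. It has a basis $f_1,f_2,f_3$ of type $A_3$, on each element of which the Kervaire form equals $1$. The form vanishes on the generator $f_1+f_3$ of $R$, and $\Lambda/R$ has Arf invariant one.

In both cases unimodularity gives $\Lambda=R^\perp$. So the signature, respectively the Kervaire invariant, of the trace equals that of $\Lambda/R$. The operation therefore adds a generator of $bP_{2n+2}$.

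Repeating it in disjoint subintervals of $I$ reaches every element of this group, including the standard sphere. Each resulting manifold $\Sigma$ has a minimal foliation and a closed 2-form that is symplectic on the leaves. Since $H^2(\Sigma;\mathbb R)=0$, this form is exact. The theorem is proved. ∎
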